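\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,parskip,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\di}{{\rm d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tcd}{\mathsf{TCD}}
\newcommand{\tmcp}{\mathsf{TMCP}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sfd}{\mathsf{d}}

\title{The splitting theorem for manifolds with\\ H\"older continuous Lorentzian metrics}
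\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove the Lorentzian splitting theorem for globally hyperbolic spacetimes with a H\"older continuous metric and non-negative timelike Ricci curvature in the synthetic sense. We assume neither weak differentiability of the metric nor the absence of causal bubbles. If the synthetic dimension equals the dimension of the manifold, the timelike measure contraction property suffices.
\end{abstract}
\tableofcontents

\section{Introduction}

By the theorem of Cheeger and Gromoll \cite{CG}, a complete Riemannian manifold of non-negative Ricci curvature which contains a line is a product. Gigli \cite{Gig} extended this to infinitesimally Hilbertian $\mathsf{CD}(0,N)$ spaces, and much of the structure theory of these spaces rests on his result. For smooth spacetimes satisfying the strong energy condition, the corresponding theorem is due to Eschenburg \cite{Esc}, Galloway \cite{Gal} and Newman \cite{New}.

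A synthetic form of the strong energy condition is now available. Following McCann \cite{McC} and Mondino--Suhr \cite{MSu}, Cavalletti and Mondino \cite{CM} defined the timelike curvature-dimension condition $\tcd(0,N)$ and the weaker timelike measure contraction property $\tmcp(0,N)$ on the Lorentzian length spaces of \cite{KS}. The authors of \cite{Oct} introduced infinitesimal Minkowskianity and proved a d'Alembertian comparison theorem, with a synthetic splitting theorem as their stated goal. Ryborz \cite{Ryb} showed that every causally simple spacetime with a continuous metric is infinitesimally Minkowskian. Such spacetimes are therefore a basic test case for the expected theorem.

Under timelike \emph{sectional} curvature bounds, there is a synthetic splitting theorem \cite{BORS} and a quantitative one \cite{GGM}. Under Ricci bounds, the lowest regularity reached in the literature known to us is $g\in C^1$. This is the theorem of Braun, Gigli, McCann, Ohanyan and S\"amann \cite{BGMOS2}, which builds on their elliptic proof in the smooth case \cite{BGMOS1} and uses the distributional Ricci tensor. The Lipschitz case is left open in \cite{BS}.

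Below Lipschitz regularity there are two further obstacles. First, a H\"older continuous metric has in general no connection, no distributional curvature and no Bochner formula. Second, causality theory degenerates: light cones may bubble \cite{ChG}, chronological futures need not be open \cite{GKSS}, and a maximiser may be timelike on one segment and null on another \cite{SS}. We show that the splitting theorem holds nevertheless.

A \emph{timelike line} is a map $\gamma\colon\R\to M$ with $\ell(\gamma_s,\gamma_t)=t-s$ for all $s<t$, where $\ell$ is the time separation. No continuity of $\gamma$ is required. Our main result reads as follows.

\begin{maintheorem}\label{mainthm}
Let $(M,g)$ be a connected, globally hyperbolic spacetime of dimension $n\ge2$ and let $\mm=e^{-V}\vol_g$, where $g$ and $V$ are of class $C^{0,\alpha}_{\rm loc}$ for some $\alpha\in(0,1)$. Assume one of the following:
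\begin{itemize}
\item[(a)] $V=0$ and $(M,\ell,\vol_g)$ satisfies $\tmcp(0,n)$;
\item[(b)] $(M,\ell,\mm)$ satisfies $\tcd_q(0,N)$ for some $q\in(0,1)$ and $N\in(1,\infty)$.
\end{itemize}
If $M$ contains a timelike line $\gamma$, then there are a $C^1$-manifold $S$, a complete continuous Riemannian metric $h$ on $S$, and a $C^1$-diffeomorphism $\Phi\colon\R\times S\to M$ such that
\[
\Phi^*g=-\di t^2+h,
\]
$V\circ\Phi$ does not depend on $t$, and $\gamma=\Phi(\cdot,o)$ for some $o\in S$.
\end{maintheorem}

Alternative (a) asks only for a bound on the contraction of volumes towards a point, in both time directions. For general metric measure spaces, measure contraction does not imply splitting \cite{KR}. By \cite{BS}, (a) holds for every globally hyperbolic Lipschitz spacetime with distributionally non-negative timelike Ricci curvature, so the theorem applies to these. Alternative (b) covers the uniform limits of smooth spacetimes satisfying the strong energy condition considered in \cite{MRS}, whenever the limit is H\"older continuous.

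For merely continuous metrics the conclusion of Theorem \ref{mainthm} is false, see Remark \ref{rem:continuous}. We do not settle whether such spacetimes still split at the level of the time separation.

The proof has three steps.
\begin{itemize}
\item We consider the set $\Omega$ covered by $C^1$ timelike curves along which the two Busemann functions of $\gamma$ agree and grow at unit rate. We show that $\Omega$ is non-empty and open, and that it carries a divergence-free unit gradient field $U$ (Proposition \ref{prop:open}). This step follows the strategy of \cite{BGMOS1,BGMOS2}, with a variational estimate in place of the geodesic equation.
\item We show that the flow of $U$ is isometric (Proposition \ref{prop:local}). This needs a substitute for the Bochner formula. In case (a), we blow up the time separation along a flow line. A mean value inequality and a volume bound constrain the limit from opposite sides and force it to be quadratic. In case (b), we derive a two-point maximum principle from the convexity of the entropy.
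\item We show that $\Omega=M$. If not, we touch $M\setminus\Omega$ with a coordinate ball. A conservation law along maximisers inside the ball prevents $U$ from approaching the light cone at the touching point. This is how causal pathologies are ruled out.
\end{itemize}

Section \ref{sec2} contains the curvature conditions and Section \ref{sec3} two analytic lemmas. Section \ref{sec4} treats maximisers and distance functions. The three steps are carried out in Sections \ref{sec5}, \ref{sec6} and \ref{sec7}.

\subsection*{Notation}
We write $n=d+1$, $\eta=\mathrm{diag}(-1,1,\ldots,1)$, and $\omega_d$ for the volume of the unit ball in $\R^d$. For causal vectors and covectors, $|w|_g=\sqrt{-g(w,w)}$, while $|\cdot|$ is the Euclidean norm in a chart. We set $\nabla f=g^{-1}\di f$. Causal curves are Lipschitz and future directed. A \emph{unit vector} is a future directed timelike vector with $|w|_g=1$. The \emph{slope} of $w=(w^0,w')\in\R\times\R^d$ with $w^0>0$ is $|w'|/w^0$. A smooth chart is \emph{adapted} to a unit vector $\xi\in T_pM$ if $p=0$, $g(0)=\eta$ and $\xi=e_0$.

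Divergences are weak and refer to $\mm$. Thus $\Div X\le\kappa$ means that $-\int\di\varphi(X)\,\di\mm\le\int\kappa\varphi\,\di\mm$ for all compactly supported Lipschitz functions $\varphi\ge0$.

\section{Synthetic timelike Ricci bounds for continuous metrics}\label{sec2}

Let $g$ be continuous and globally hyperbolic, that is, strongly causal with compact causal diamonds. As in \cite{Ryb}, $\ell(x,y)$ is the supremum of the lengths of causal curves from $x$ to $y$, and $\ell(x,y)=-\infty$ if there is none. We use the following facts from \cite{Sam}:
\begin{itemize}
\item the causal relation $\le$ is closed, and $J^+(K)\cap J^-(K')$ is compact for compact $K,K'$;
\item $\ell<\infty$, and $\ell$ is upper semicontinuous;
\item any two points $x\le y$ are joined by a \emph{maximiser}, i.e., a causal curve of length $\ell(x,y)$.
\end{itemize}
The next lemma is a variant of the computation of the causal speed in \cite{Ryb}.

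\begin{lemma}\label{lem:blowup}
In an adapted chart, let $x_j,y_j\to0$ and $(y_j-x_j)/r_j\to w\ne0$, where $r_j>0$. If $w$ is future directed and $\eta$-timelike, then $x_j\le y_j$ for large $j$. If $x_j\le y_j$ for large $j$, then $w$ is $\eta$-causal and $\ell(x_j,y_j)/r_j\to|w|_\eta$.
\end{lemma}
\begin{proof}
Straight segments give the first claim and the lower bound. By strong causality, the causal curves from $x_j$ to $y_j$ converge to the origin. For each $\e>0$ they are therefore eventually causal for the constant metric $\eta-\e(\di x^0)^2$, and no shorter in this metric than in $g$. This gives the rest.
\end{proof}

If $\ell(x,y)>0$ and $t\in(0,1)$, we put
\[
\sZ_t(x,y):=\{z:\ \ell(x,z)=t\,\ell(x,y),\ \ell(z,y)=(1-t)\,\ell(x,y)\}.
\]
Each such $z$ lies on a maximiser from $x$ to $y$. For sets, $\sZ_t(B,A)$ is the union over $x\in B$ and $y\in A$. If $A$ is compact and $\ell(o,\cdot)$ is positive and continuous on $A$, then $\sZ_t(o,A)$ is compact. This follows from upper semicontinuity and the reverse triangle inequality.

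\begin{definition}\label{def:tmcp}
We say that $\tmcp(0,N)$ holds if the following is true for both time orientations. Whenever $A$ is compact and $\ell(o,\cdot)$ is positive and continuous near $A$,
\[
\mm(\sZ_t(o,A))\ge t^N\mm(A)\qquad\text{for all } t\in(0,1).
\]
\end{definition}

Let $\Ent(\rho\mm)=\int\rho\log\rho\,\di\mm$, with $\Ent=+\infty$ on measures that are not absolutely continuous.

\begin{definition}\label{def:tcd}
We say that $\tcd_q(0,N)$ holds if the following is true. Let $\mu_0,\mu_1$ be probability measures with bounded densities and compact supports, such that $\ell$ has a positive lower bound near the product of the supports. Then for each $t\in(0,1)$ there are random points $x,z,y$ with laws $\mu_0,\mu_t,\mu_1$ such that the law of $(x,y)$ maximises $\int\ell^q$ among all couplings, $z\in\sZ_t(x,y)$ almost surely, and
\begin{equation}\label{eq:tcd}
e^{-\Ent(\mu_t)/N}\ge(1-t)\,e^{-\Ent(\mu_0)/N}+t\,e^{-\Ent(\mu_1)/N}.
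\end{equation}
\end{definition}

We have kept only the part of the usual definitions that we need. Definition \ref{def:tcd} follows from the weak entropic condition of \cite{CM}. By Jensen's inequality, Definition \ref{def:tmcp} follows from the future and past measure contraction properties of \cite{CM} or \cite{Bra23}. Note that \eqref{eq:tcd} implies
\begin{equation}\label{eq:convex}
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\,\Ent(\mu_1).
\end{equation}
The next lemma is known when $\max(\ell,0)$ is continuous \cite{CM}.

\begin{lemma}\label{lem:tcdtmcp}
$\tcd_q(0,N)$ implies $\tmcp(0,N)$.
\end{lemma}
\begin{proof}
Let $o$ and $A$ be as in Definition \ref{def:tmcp}, with $\mm(A)>0$. Choose closed coordinate balls $B_j$ in the interior of $J^-(o)$ which shrink to $o$. We apply \eqref{eq:tcd} to the normalised restrictions of $\mm$ to $B_j$ and $A$. By Jensen's inequality, the closure of $\sZ_t(B_j,A)$ has measure at least $t^N\mm(A)$.

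These sets lie in a common compact set. Let $z_j\in\sZ_t(x_j,y_j)$ with $x_j\in B_j$ and $y_j\in A$, and suppose that $z_j\to z$ and $y_j\to y$. Since $\ell(x_j,y_j)\ge\ell(o,y_j)\to\ell(o,y)$, upper semicontinuity gives $\ell(o,z)\ge t\ell(o,y)$ and $\ell(z,y)\ge(1-t)\ell(o,y)$. Hence $z\in\sZ_t(o,y)$. So every neighbourhood of $\sZ_t(o,A)$ contains $\sZ_t(B_j,A)$ for large $j$, and the claim follows. Definition \ref{def:tcd} is symmetric under time reversal.
\end{proof}

Finally, we record how ellipticity will arise. For unit vectors $X,X'$ at the same point, let $Y:=(X+X')/|X+X'|_g$ and $\omega:=g(X-X',\cdot)$. Then
\begin{equation}\label{eq:elliptic}
\omega(Y)=0,\qquad X-X'=(g^{-1}+2Y\otimes Y)\,\omega,
\end{equation}
and the matrix $g^{-1}+2Y\otimes Y$ is positive definite.

\section{Preliminary results from analysis}\label{sec3}

Let $Lw=\partial_i(a^{ij}\partial_jw)$ be uniformly elliptic with bounded measurable coefficients. If $w\in W^{1,2}(B_{4R})$ is non-negative and $Lw\le\kappa$ for a constant $\kappa\ge0$, then by \cite[Theorems 8.18 and 8.17]{GT} there is $s>1$ such that
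\begin{align}
R^{-n/s}\|w\|_{L^s(B_{2R})}&\le C\big(\inf_{B_R}w+\kappa R^2\big),\label{eq:harnack}\\
\sup_{B_R}(\lambda-w)_+&\le C\big(R^{-n/2}\|(\lambda-w)_+\|_{L^2(B_{2R})}+\kappa R^2\big)\qquad(\lambda\in\R).\label{eq:localmax}
\end{align}
Now suppose the coefficients are H\"older continuous. Then the following holds, see \cite[Sections 8.10 and 8.11]{GT}.
\begin{itemize}
\item Weak solutions of $Lw=\kappa$ with $\kappa\in L^\infty$ are $C^1$.
\item The Dirichlet problem on a ball is solvable for continuous boundary data.
\item Locally uniform limits of solutions of $Lw=0$ are solutions.
\item Near each point there are $C^1$-coordinates $k^0,\ldots,k^d$ with $Lk^i=0$. They are obtained by solving the Dirichlet problem on a small ball with linear boundary data, as in \cite{Tay}.
\end{itemize}

\begin{lemma}\label{lem:rigidity}
Let $\tau>0$ and $E_*(\zeta):=|\zeta'|^2/(2\tau)$ for $\zeta=(\zeta^0,\zeta')\in\R\times\R^d$. Let $E_j\ge0$ be Lipschitz functions on balls exhausting $\R^n$, with $E_j(0)=0$. Assume that
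\[
\partial_i(a_j^{ik}\partial_kE_j)\le\kappa_j,\qquad Y_j\cdot DE_j=0,
\]
where $a_j\to\mathrm{Id}$, $\kappa_j\to d/\tau$ and $Y_j\to e_0$ in $L^\infty_{\rm loc}$. Assume also that for all $\lambda,R>0$,
\begin{equation}\label{eq:volhyp}
\limsup_{j\to\infty}\mathcal L^n\{E_j<\lambda,\ |\zeta^0|<1,\ |\zeta'|<R\}\le2\omega_d(2\tau\lambda)^{d/2}.
\end{equation}
Then $E_j\to E_*$ in $L^1_{\rm loc}$, and $\liminf_jE_j(\zeta_j)\ge E_*(\zeta)$ whenever $\zeta_j\to\zeta$.
\end{lemma}
\begin{proof}
By \eqref{eq:harnack}, for each $R$ and all large $j$ the $L^s$-mean of $E_j$ on $B_R(0)$ is at most $CR^2$, with $C$ independent of $R$. The truncations $\min(E_j,\lambda)$ satisfy the same two differential relations as $E_j$. By Caccioppoli's inequality they are bounded in $W^{1,2}_{\rm loc}$. Hence a subsequence of $(E_j)$ converges in $L^1_{\rm loc}$ and almost everywhere to some $E\ge0$, and the truncations converge weakly in $W^{1,2}_{\rm loc}$. It follows that $\partial_0E=0$ and $\Delta E\le d/\tau$.

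From now on we regard $E$ and $E_*$ as functions on $\R^d$. The function $E-E_*$ is superharmonic, and its means over the balls $B_R(0)\subset\R^d$ tend to zero as $R\to0$. These means are non-increasing in $R$, so
\[
\int_{B_R}E\le\int_{B_R}E_*\qquad\text{for all }R>0.
\]
On the other hand, \eqref{eq:volhyp} and Fatou's lemma give $\mathcal L^d\{E<\lambda\}\le\mathcal L^d\{E_*<\lambda\}$ for all $\lambda$. With $\lambda=R^2/(2\tau)$ we obtain
\[
\int_{B_R}(\lambda-E)\le\int_{\R^d}(\lambda-E)_+\le\int_{\R^d}(\lambda-E_*)_+=\int_{B_R}(\lambda-E_*)\le\int_{B_R}(\lambda-E).
\]
So equality holds throughout. Therefore $E\le\lambda$ almost everywhere in $B_R$, and $E\ge\lambda$ almost everywhere outside. As $R$ is arbitrary, $E=E_*$, and the whole sequence converges.

Let $\lambda<E_*(\zeta)$, and let $R$ be so small that $E_*>\lambda$ on $B_{2R}(\zeta)$. Then \eqref{eq:localmax} gives $\limsup_j\sup_{B_R(\zeta)}(\lambda-E_j)_+\le CR^2$. Letting $R\to0$ proves the last claim.
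\end{proof}

\begin{lemma}\label{lem:entropy}
Let $\mu=s^2\mm$ be a probability measure, where $s\ge0$ is Lipschitz with compact support in a chart. Let $w$ be a bounded Borel vector field. For small $t>0$, let $\pi_t$ be a coupling of $\mu$ with a measure $\mu_t$ such that $z=x+tw(x)+o(t)$ for $\pi_t$-almost every $(x,z)$, with a uniform error. Then
\[
\liminf_{t\to0}\frac{\Ent(\mu_t)-\Ent(\mu)}t\ge\int\di(s^2)(w)\,\di\mm.
\]
\end{lemma}
\begin{proof}
Choose $\Lambda>0$ with $|s(z)-s(x)|\le\Lambda t$ almost surely, and a compact set $K$ containing all the supports. By Jensen's inequality,
\[
\Ent(\mu_t)-\Ent(\mu)\ge\int2\log\frac{s(z)+\Lambda t}{s(x)}\,\di\pi_t-\log\int_K(s+\Lambda t)^2\,\di\mm.
\]
The last logarithm is $2\Lambda t\int s\,\di\mm+O(t^2)$. The first integrand is non-negative. After division by $t$ it tends to $2(\di s(w)+\Lambda)/s$ for $\mu$-almost every $x$, uniformly in the admissible $z$. Fatou's lemma gives the claim, since the terms containing $\Lambda$ cancel.
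\end{proof}

\section{Maximisers and distance functions for H\"older metrics}\label{sec4}

\begin{assumption}
From now on the hypotheses of Theorem \ref{mainthm} are in force, with $N:=n$ in case (a). By Lemma \ref{lem:tcdtmcp}, $\tmcp(0,N)$ holds in both cases.
\end{assumption}

A maximiser may have null pieces. The next lemma shows that it stays timelike for a definite time once it is timelike somewhere. The argument is modelled on \cite{LY}; see also \cite{LLS}.

\begin{lemma}\label{lem:regularity}
In every adapted chart there are a ball $W$ around $0$ and a constant $C$ with the following property. Let $\sigma$ be a maximiser in $W$, parametrised by $x^0$, which has a chord or a one-sided tangent of slope at most $1/4$. Then $\sigma$ is $C^1$, its tangents have slope at most $1/2$, and $|\dot\sigma_s-\dot\sigma_t|\le C|s-t|^{\alpha/2}$.
\end{lemma}
\begin{proof}
Take $W$ so small that $g$ is close to $\eta$ on $W$. In particular, causal vectors have slope at most $1.1$. Write $\sigma_t=(t,c_t)$ for $t\in I$, and let $a_J$ be the mean of $\dot c$ over an interval $J\subset I$.

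\textbf{Claim.} If $|a_J|\le0.8$, then $\int_J|\dot c-a_J|^2\le C|J|^{1+\alpha}$.

\textit{Proof of the claim.} Let $r=|J|$, $x\in\sigma(J)$ and $G:=g(x)-C_1r^\alpha(\di x^0)^2$. For a suitable $C_1$, we have $G\le g\le G+2C_1r^\alpha$ on all vectors $(1,a)$ with $|a|\le2$ based on $\sigma(J)$ or on its chord. The function $F(a):=|(1,a)|_G$ is the square root of a quadratic polynomial close to $1-|a|^2$. Hence $D^2F\le-\frac12\mathrm{Id}$ on its domain. Since $\sigma|_J$ is at least as long as its chord, expanding $F$ at $a_J$ gives
\[
r\big(F(a_J)-Cr^\alpha\big)\le\int_JF(\dot c)\le rF(a_J)-\frac14\int_J|\dot c-a_J|^2.
\]
This proves the claim.

Let $J\subset J'$ with $|J'|\le2|J|$, and suppose that $|a_J|\le1/2$ or $|a_{J'}|\le1/2$. Then $|a_{J'}|\le0.8$, so the claim gives $|a_J-a_{J'}|\le C|J'|^{\alpha/2}$. By assumption, $|a_J|\le0.3$ for some $J$. We pass from this interval to $I$ by doubling, and from $I$ to any other subinterval by halving. The errors add up to at most $C|I|^{\alpha/2}$, which is less than $0.2$ if $W$ is small. Thus $|a_J|\le1/2$ for all $J$, and the claim applies to every subinterval. Campanato's criterion finishes the proof.
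\end{proof}

Let $K$ be a compact set of unit vectors. A finite covering gives $\tau_K>0$ with the following property. If a maximiser has a tangent direction in $K$ at some point, then within proper time $\tau_K$ of that point it is $C^1$ and timelike. Its unit tangent is bounded and $\frac\alpha2$-H\"older continuous there, with constants depending only on $K$.

\begin{definition}
The function $f=\ell(o,\cdot)$ is \emph{$K$-tame} on an open set $O$ if $f>0$ on $O$ and every maximiser from $o$ to a point of $O$ has a final unit tangent, which lies in $K$. Tameness of $\ell(\cdot,o)$ is defined by reversing time.
\end{definition}

Put $\beta:=\alpha/(4+\alpha)$. Part (iii) below is a form of the d'Alembertian comparison of \cite{Oct}.

\begin{lemma}\label{lem:tame}
Let $f=\ell(o,\cdot)$ be $K$-tame on $O$.
\begin{itemize}
\item[(i)] If $\xi$ is the final unit tangent of a maximiser from $o$ to $x\in O$, then in a chart
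\[
f(y)\ge f(x)-g(\xi,y-x)-C|y-x|^{1+\beta}\qquad\text{for }|y-x|\le1/C.
\]
Here $C$ depends only on $K$, the chart, and a positive lower bound for $f(x)$.
\item[(ii)] $f$ is locally Lipschitz on $O$. If $f$ is differentiable at $x$, then $\xi=X(x)$, where $X:=-\nabla f$.
\item[(iii)] $\Div X\le(N-1)/f$ on $O$.
\end{itemize}
For $f=\ell(\cdot,o)$ the time-reversed statements hold. In particular, $\nabla f$ is the initial unit tangent and $\Div\nabla f\ge-(N-1)/f$.
\end{lemma}
\begin{proof}
Let $r=|y-x|$ and $s=r^{1-\beta}$. Let $z$ be the point of the maximiser at proper time $s$ before $x$. Then $x-z=s\xi+O(s^{1+\alpha/2})$. The straight segment from $z$ to $y$ is timelike and gives
\[
\ell(z,y)\ge s-g(\xi,y-x)-C\big(s^{1+\alpha/2}+r^2/s\big).
\]
Both error terms equal $r^{1+\beta}$. As $f(y)\ge f(x)-s+\ell(z,y)$, we get (i). Part (ii) follows by using (i) at both $x$ and $y$.

For (iii), let $\varphi\ge0$ be Lipschitz with compact support in $O$ and in a chart. Let $\varphi_t(z)$ be the maximum of $\varphi(y)$ over all $y\in\operatorname{supp}\varphi$ with $z\in\sZ_{1-t}(o,y)$, and put $\varphi_t(z)=0$ if there is no such $y$. For $c>0$ we have $\{\varphi_t\ge c\}=\sZ_{1-t}(o,\{\varphi\ge c\})$. So $\tmcp(0,N)$ gives
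\[
\int\varphi_t\,\di\mm\ge(1-t)^N\int\varphi\,\di\mm.
\]
For small $t$, any such pair satisfies $|y-z|\le Ct$. If $f$ is differentiable at $z$, then $y=z+tf(z)X(z)+o(t)$. Hence $(\varphi_t-\varphi)/t$ is bounded above and supported in a fixed compact set, and its upper limit is at most $f\,\di\varphi(X)$ almost everywhere. This includes the case in which no $y$ exists, because $\di\varphi=0$ almost everywhere on $\{\varphi=0\}$. Fatou's lemma yields
\[
\int f\,\di\varphi(X)\,\di\mm\ge-N\int\varphi\,\di\mm.
\]
Replacing $\varphi$ by $\varphi/f$ and using $\di f(X)=1$ gives (iii).
\end{proof}

\section{The Busemann functions}\label{sec5}

For $T>0$ put $u_T:=T-\ell(\cdot,\gamma_T)$ and $v_T:=\ell(\gamma_{-T},\cdot)-T$. By the reverse triangle inequality, $u_T$ is non-increasing in $T$, $v_T$ is non-decreasing in $T$, and $v_T\le u_T$. Let $v\le u$ be the limits, which may be infinite. Each of these functions $f$ satisfies
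\begin{equation}\label{eq:steep}
f(y)\ge f(x)+\ell(x,y)\qquad\text{for }x\le y.
\end{equation}
Moreover, $u(\gamma_t)=v(\gamma_t)=t$. The following notion is close to the line-adapted curves of \cite{BGMOS2}.

\begin{definition}
A $C^1$-curve $\sigma$ with unit tangent, defined on an open interval, is \emph{calibrated} if $u(\sigma_t)=v(\sigma_t)=t+c$ for some $c\in\R$. The union of all calibrated curves is denoted by $\Omega$. On $\Omega$ we write $b:=u=v$.
\end{definition}

The set $\Omega$ is not empty. Indeed, along a maximiser from $\gamma_0$ to $\gamma_1$, both $u$ and $v$ equal proper time by \eqref{eq:steep}. This maximiser has positive length, so it has a timelike tangent at some interior point. Near that point it is calibrated by Lemma \ref{lem:regularity}.

The next lemma replaces the regularity theory for Busemann functions in \cite{Esc,GH}.

\begin{lemma}\label{lem:corays}
Let $\sigma$ be calibrated, let $p=\sigma_0$, and let $K$ be a compact neighbourhood of $\dot\sigma_0$ among unit vectors. Then there is a neighbourhood of $p$ on which $\ell(\cdot,\gamma_T)$ and $\ell(\gamma_{-T},\cdot)$ are $K$-tame for all large $T$.
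\end{lemma}
\begin{proof}
We treat $\ell(\cdot,\gamma_T)$ in a chart adapted to $\dot\sigma_0$. Subtracting a constant from all Busemann functions, we assume $b(p)=0$. Let $x_j\to p$ and $T_j\to\infty$. Choose $r_j\to0$ so slowly that $|x_j|=o(r_j)$ and $u_{T_j}(\sigma_{r_j})=r_j+o(r_j)$. By Lemma \ref{lem:blowup} and \eqref{eq:steep},
\[
u_{T_j}(x_j)\le u_{T_j}(\sigma_{r_j})-\ell(x_j,\sigma_{r_j})=o(r_j).
\]
In particular, $\ell(x_j,\gamma_{T_j})\to\infty$. So any maximiser from $x_j$ to $\gamma_{T_j}$ passes through a point $y_j=x_j+r_j(1,a_j)$. Along a subsequence, $a_j\to a$ with $|a|\le1$. We have
\[
-r_j+\ell(\sigma_{-r_j},y_j)\le v(y_j)\le u_{T_j}(y_j)=u_{T_j}(x_j)+\ell(x_j,y_j).
\]
Dividing by $r_j$ and using Lemma \ref{lem:blowup}, we get $\sqrt{4-|a|^2}\le1+\sqrt{1-|a|^2}$. This forces $a=0$. By Lemma \ref{lem:regularity}, the maximisers have initial unit tangents, and these converge to $e_0$. Since the sequences were arbitrary, the lemma follows.
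\end{proof}

\begin{proposition}\label{prop:open}
The set $\Omega$ is open and $b\in C^{1,\beta}_{\rm loc}(\Omega)$. The field $U:=-\nabla b$ consists of unit vectors and satisfies $\Div U=0$. Its integral curves are precisely the calibrated curves.
\end{proposition}
\begin{proof}
Let $p\in\Omega$ lie on the calibrated curve $\sigma$. Choose $K$ and a small ball $O$ around $p$ as in Lemma \ref{lem:corays}, with $O$ contained in a causal diamond with vertices on $\sigma$. For large $T$, the functions $u_T,v_T$ are uniformly bounded on $O$. By Lemma \ref{lem:tame} they are equi-Lipschitz, so they converge uniformly. Moreover, at each $x\in O$ there is $\xi\in K$ with
\begin{equation}\label{eq:super}
u_T(y)\le u_T(x)-g(\xi,y-x)+C|y-x|^{1+\beta}.
\end{equation}
The same holds for $v_T$ with the opposite inequality and $-C$ in place of $C$. These inequalities pass to the limit.

Let $T\to\infty$ along the integers. If $u$ and all $u_T$ are differentiable at $x$, then \eqref{eq:super} shows that every limit point of $\di u_T(x)$ equals $\di u(x)$. The same applies to $v$. Hence $U^+:=-\nabla u$ and $U^-:=-\nabla v$ lie in $K$ almost everywhere, and Lemma \ref{lem:tame}(iii) gives
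\[
\Div U^-\le0\le\Div U^+.
\]
The function $u-v\ge0$ has gradient $U^--U^+$. By \eqref{eq:elliptic}, it is a supersolution of a uniformly elliptic equation in divergence form. It is continuous and vanishes at $p$, so by \eqref{eq:harnack} it vanishes near $p$.

There $u=v$ has first order expansions from above and from below at every point, with uniform error $C|y-x|^{1+\beta}$. It is therefore $C^{1,\beta}$, and $U^+=U^-$ is divergence free. By Peano's theorem, every point near $p$ lies on an integral curve of this field, and these curves are calibrated. Thus $\Omega$ is open. Conversely, a calibrated curve satisfies $-g(U,\dot\sigma)=1$, which forces $\dot\sigma=U$.
\end{proof}

The set $\Omega$ can only end where $U$ approaches the light cone.

\begin{lemma}\label{lem:closed}
If $x_j\in\Omega$ converge to $p\in M$ and the vectors $U(x_j)$ are bounded in a chart, then $p\in\Omega$.
\end{lemma}
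\begin{proof}
We may assume that $U(x_j)$ converges to a unit vector. By Lemma \ref{lem:corays}, we can choose $T_j\to\infty$ and maximisers from $\gamma_{-T_j}$ to $x_j$ and from $x_j$ to $\gamma_{T_j}$ whose unit tangents at $x_j$ are within $1/j$ of $U(x_j)$. We can also arrange that both have length at least $1$, and that $u_{T_j}(x_j)$ and $v_{T_j}(x_j)$ are within $1/j$ of $b(x_j)$.

Let $\sigma^j$ be their concatenation, parametrised by proper time with $\sigma^j_0=x_j$. By Lemma \ref{lem:regularity}, there is $\tau\in(0,1)$ such that a subsequence converges on $[-\tau,\tau]$ to a $C^1$-curve $\sigma$ with unit tangent and $\sigma_0=p$.

Let $|t|<\tau-\delta$, where $\delta>0$. For large $j$ we have $\sigma_{\tau-\delta}\le\sigma^j_\tau$, and hence $\ell(\sigma_t,\sigma_\tau^j)\ge\tau-\delta-t$. Since $u_{T_j}(\sigma^j_\tau)=u_{T_j}(x_j)+\tau$, \eqref{eq:steep} gives the last of the inequalities
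\[
b(x_j)+t-\delta-1/j\le v(\sigma_t)\le u(\sigma_t)\le b(x_j)+t+\delta+1/j.
\]
The first one is symmetric. It follows that $b(x_j)$ converges and that $\sigma$ is calibrated.
\end{proof}

\section{The local splitting}\label{sec6}

In this section we prove the following.

\begin{proposition}\label{prop:local}
The field $U$ generates a local flow $F$ on $\Omega$ of class $C^1$, which preserves $g$ and $V$.
\end{proposition}

A priori, $U$ is only H\"older continuous, so even the uniqueness of its integral curves has to be proved. Put $q':=0$ in case (a) and $q':=q/(q-1)<0$ in case (b), and define
\[
\sA:=g^{-1}+(2-q')\,U\otimes U,\qquad Lk:=\Div(\sA\,\di k).
\]
The operator $L$ is elliptic with H\"older continuous coefficients. We call $k$ \emph{harmonic} if $Lk=0$. As in the regularity theory of isometries \cite{Tay,Bra26}, we will use harmonic coordinates, through the following observation:
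\begin{equation}\label{eq:principle}
\text{if $\di k(U)$ is harmonic for all harmonic $k$, then $U$ has a $C^1$ local flow.}
\end{equation}
Indeed, the components of $U$ in harmonic coordinates are then $C^1$.

Fix $p\in\Omega$ and a chart adapted to $U(p)$. Let $W\Subset\Omega$ be a ball as in Lemma \ref{lem:regularity}. We take it so small that it carries harmonic coordinates, and that $g$ and $U$ are close to $\eta$ and $e_0$ on it. By strong causality, there is a smaller ball $W'$ around $p$ such that maximisers with endpoints in $W'$ stay in $W$. Throughout the section, the number $\tau>0$ and the distance from $p$ of the points considered are small compared with the radius of $W'$.

For $x,y\in W'$ we define the excess
\[
E(x,y):=b(y)-b(x)-\ell(x,y)\ge0.
\]
Let $R_\tau$ be the set of pairs with $E(x,y)=0$ and $\ell(x,y)=\tau$. By the equality case of the reverse Cauchy--Schwarz inequality, these are the pairs joined by an integral curve of $U$ in time $\tau$.

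Let $\mathcal C_x$ be the set of $y\in W'$ with $y^0>x^0$ for which $y-x$ has slope less than $1/4$. By Lemma \ref{lem:regularity}, $\ell(x,\cdot)$ is $K$-tame on $\mathcal C_x$, with $K$ independent of $x$. If $W$ is small enough, then
\begin{equation}\label{eq:lateral}
E(x,y)\ge\ell(x,y)/100\qquad\text{when $y-x$ has slope $1/4$.}
\end{equation}

\subsection{Measure contraction in the sharp dimension}

Here we assume (a). The monotonicity in the next proof is a relativistic analogue of the Cheeger--Yau comparison for Gaussians \cite{CY}.

\begin{lemma}\label{lem:volume}
As $c,\delta\to0$, uniformly in $x$,
\[
\vol_g\{y\in\mathcal C_x:\ E(x,y)<c,\ |\ell(x,y)-\tau|<\delta\}\le(1+o(1))\,2\delta\,\omega_d(2\tau c)^{d/2}.
\]
\end{lemma}
\begin{proof}
Write $f=\ell(x,\cdot)$, $E=E(x,\cdot)$, $X=-\nabla f$ and $Y=X+U$. Then $\nabla E=X-U$. Hence on $\mathcal C_x$,
\[
\di E(Y)=0,\qquad\di f(Y)=1-g(X,U)\ge2,\qquad\Div Y\le\frac df\le\frac{d}{2f}\,\di f(Y).
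\]
We test the last inequality with $\chi(E)\psi(f)f^{-d/2}$. Here $\chi,\psi\ge0$ are Lipschitz, $\chi=0$ on $[c,\infty)$, and $\psi$ has compact support in $(100c,2\tau)$. By \eqref{eq:lateral}, this function has compact support in $\mathcal C_x$. We obtain
\[
\int_{\mathcal C_x}\chi(E)\,\psi'(f)\,f^{-d/2}\,\di f(Y)\,\di\vol_g\ge0.
\]
Let $\chi$ increase to the indicator function of $[0,c)$, and let $\nu$ be the restriction of $f^{-d/2}\di f(Y)\vol_g$ to $\mathcal C_x\cap\{E<c\}$. Then $f_\#\nu$ has a non-increasing density on $(100c,2\tau)$. For fixed $R>100$ and small $c,\delta$, we conclude that
\begin{equation}\label{eq:monotone}
\frac{\nu\{|f-\tau|<\delta\}}{2\delta}\le\frac{\nu\{Rc<f<2Rc\}}{Rc}.
\end{equation}
To evaluate the right-hand side, we rescale by $1/c$ around $x$, using linear coordinates $\zeta$ in which $g(x)=\eta$ and $U(x)=e_0$. By Lemmas \ref{lem:blowup} and \ref{lem:regularity}, we have
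\[
f/c\to|\zeta|_\eta,\qquad E/c\to\zeta^0-|\zeta|_\eta,\qquad X\to\zeta/|\zeta|_\eta
\]
on the region in question, uniformly in $\zeta$ and $x$. Let $\phi$ denote the distance from $e_0$ in the unit hyperboloid $\mathbb H^d$. Then the right-hand side of \eqref{eq:monotone} equals
\[
(1+o(1))\frac{c^{d/2}}R\int_R^{2R}s^{d/2}\int_{\{\cosh\phi<1+1/s\}}(1+\cosh\phi)\,\di\vol_{\mathbb H^d}\,\di s
=2\omega_d(2c)^{d/2}\big(1+O(1/R)+o(1)\big).
\]
The left-hand side of \eqref{eq:monotone} is at least $(\tau+\delta)^{-d/2}/\delta$ times the volume to be estimated. As $R$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:quadratic}
Let $(x_j,y_j)\in R_\tau$ and $r_j\searrow0$. Let $I_j\colon(\R^n,\eta)\to(T_{y_j}M,g)$ be linear isometries with $I_je_0=U(y_j)$. Then the functions
\[
E_j(\zeta):=r_j^{-2}E(x_j,y_j+r_jI_j\zeta)
\]
satisfy the conclusions of Lemma \ref{lem:rigidity}. The same holds for the analogous rescalings of $E(\cdot,y_j)$ around $x_j$.
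\end{lemma}
\begin{proof}
We use the notation of the previous proof with $x=x_j$. A ball of fixed radius around $y_j$ lies in $\mathcal C_{x_j}$. On it, Lemma \ref{lem:tame}(i) and $b\in C^{1,\beta}$ give, for almost every $y$ and all nearby $y'$,
\[
0\le E(y')\le E(y)+\di E_y(y'-y)+C|y'-y|^{1+\beta}.
\]
If $|y-y_j|=O(r_j)$, then $E(y)=O(r_j)$. Choosing $|y'-y|=\sqrt{r_j}$ in the appropriate direction shows that $\di E_y\to0$ uniformly for such $y$. So in the rescaled coordinates both $X$ and $U$ converge to $e_0$ in $L^\infty_{\rm loc}$.

Now $\Div(X-U)\le d/f$ and \eqref{eq:elliptic} give the two differential hypotheses of Lemma \ref{lem:rigidity}. On the set in \eqref{eq:volhyp}, we have
\[
|f-\tau|=|b-b(y_j)-E|<(1+o(1))\,r_j.
\]
Hence \eqref{eq:volhyp} follows from Lemma \ref{lem:volume} with $c=\lambda r_j^2$ and $\delta=(1+o(1))r_j$. The last statement follows by reversing time.
\end{proof}

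\begin{proof}[Proof of Proposition \ref{prop:local} in case (a)]
Let $\hat g:=g+2\,\di b\otimes\di b$. This is a Riemannian metric with $\hat g^{-1}=\sA$ and $\vol_{\hat g}=\vol_g$. We denote its distance by $\sfd$.

\textbf{Claim 1.} Integral curves of $U$ are unique.

\textit{Proof of claim 1.} The set $\{y:(x,y)\in R_\tau\}$ is connected by Kneser's theorem \cite[Theorem II.4.1]{Har}. If it were not a single point, it would contain points $z_j\to y$ with $z_j\neq y$. These satisfy $E(x,z_j)=0$ and $b(z_j)=b(y)$. This contradicts the pointwise lower bound in Lemma \ref{lem:quadratic} with $r_j=\sfd(y,z_j)$. Backward uniqueness is symmetric. This proves claim 1.

Hence $U$ has a continuous local flow $F$. We abbreviate $\bar y:=F_{-\tau}(y)$.

\textbf{Claim 2.} If $r_j:=\sfd(y_j,z_j)\to0$, then $\sfd(\bar y_j,\bar z_j)\le(1+o(1))r_j$.

\textit{Proof of claim 2.} First assume $b(y_j)=b(z_j)$. We apply the $L^1_{\rm loc}$-convergence in Lemma \ref{lem:quadratic} to both $(\bar y_j,y_j)$ and $(\bar z_j,z_j)$. It provides points $w_j$ within $o(r_j)$ of the coordinate midpoint of $y_j$ and $z_j$ such that
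\[
\max\{E(\bar y_j,w_j),\,E(\bar z_j,w_j)\}\le(1+o(1))\frac{(r_j/2)^2}{2\tau}.
\]
By continuity of the flow, $\rho_j:=\max\{r_j,\sfd(\bar y_j,\bar w_j)\}\to0$. Also $b(\bar y_j)-b(\bar w_j)=o(r_j)$. The pointwise lower bound for $E(\cdot,w_j)$ around $\bar w_j$, at scale $\rho_j$, gives
\[
E(\bar y_j,w_j)\ge\frac{\sfd(\bar y_j,\bar w_j)^2}{2\tau}-o(\rho_j^2).
\]
Therefore $\sfd(\bar y_j,\bar w_j)\le(\frac12+o(1))r_j$. The same holds for $\bar z_j$, and we conclude by the triangle inequality.

In general, write $z_j=F_{\delta_j}(z_j')$ with $\delta_j=b(z_j)-b(y_j)$. The continuous field $U$ has $\hat g$-length one and is $\hat g$-orthogonal to the level sets of $b$. Hence
\[
\sfd(y_j,z_j)^2=(1+o(1))\big(\delta_j^2+\sfd(y_j,z_j')^2\big).
\]
The same formula holds for the images under $F_{-\tau}$. This reduces claim 2 to the first case.

By claim 2 and its time reverse, $F_\tau$ is locally bi-Lipschitz and its differential is a $\hat g$-isometry almost everywhere. So if $k$ is harmonic, then so is $k\circ F_\tau$, and so is the locally uniform limit
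\[
\di k(U)=\lim_{\tau\to0}(k\circ F_\tau-k)/\tau.
\]
By \eqref{eq:principle}, $F$ is $C^1$. It preserves $\hat g$ and $\di b$, and hence $g$.
\end{proof}

\subsection{The curvature-dimension condition}

Here we assume (b). On $\mathsf{RCD}$ spaces, the Hopf--Lax semigroup preserves upper bounds on the Laplacian \cite{MSe}. The next lemma is an infinitesimal statement of this kind. Since no heat flow is available, we prove it directly from \eqref{eq:convex}.

\begin{lemma}\label{lem:twopoint}
Let $(x_0,x_1)\in R_\tau$. For $i=0,1$, let $k_i$ be a $C^1$-function near $x_i$ such that $Lk_i$ is continuous. If the restriction of $k_0(x)-k_1(y)$ to $R_\tau$ has a local maximum at $(x_0,x_1)$, then $Lk_0(x_0)\le Lk_1(x_1)$.
\end{lemma}
\begin{proof}
For a harmonic function $k$, the function $L(k^2)=2\sA(\di k,\di k)$ is continuous. By adding small multiples of squares of harmonic coordinates, we may therefore assume that the maximum is strict. We also assume that its value is $0$. Let $B_i$ be closed balls around $x_i$ of a small radius $\varrho$. We choose $\varrho$ so that the maximum is strict on $R_\tau\cap(B_0\times B_1)$, and $y-x$ has slope less than $1/4$ near $B_0\times B_1$. On $B_0\times B_1$ the cost
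\[
c(x,y):=b(y)-b(x)-\tau-\frac\tau q\Big(\Big(\frac{\ell(x,y)}\tau\Big)^q-1\Big)
\]
is Lipschitz. By strict concavity of $s\mapsto s^q$, it is non-negative and vanishes exactly on $R_\tau$. Its optimal couplings are the maximisers of $\int\ell^q$. Below, constants do not depend on the small parameter $\e>0$.

\textbf{Step 1: choice of the measures.} Let $\chi_i:=\varrho-|\cdot-x_i|$ on $B_i$. Among pairs of continuous functions $\psi_i$ on $B_i$ with $\psi_0(x)-\psi_1(y)\le c(x,y)/\e$, we minimise $P_0P_1$, where
\[
P_0:=\int_{B_0}\chi_0^2\,e^{(k_0-\psi_0)/\e}\,\di\mm,\qquad P_1:=\int_{B_1}\chi_1^2\,e^{(\psi_1-k_1)/\e}\,\di\mm.
\]
Replacing $\psi_0$ by the largest admissible function, and then $\psi_1$ by the smallest, does not increase $P_0P_1$ and makes both functions $C/\e$-Lipschitz. Adding a common constant does not change $P_0P_1$. So there is a $C/\e$-Lipschitz minimiser by the Arzel\`a--Ascoli theorem. Define
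\[
\theta_0:=\frac{e^{(k_0-\psi_0)/\e}}{P_0},\qquad\theta_1:=\frac{e^{(\psi_1-k_1)/\e}}{P_1},\qquad\rho_i:=\chi_i^2\theta_i,\qquad\mu_i:=\rho_i\mm.
\]
The admissible pairs form a convex set. Differentiating $\log(P_0P_1)$ along segments shows that $(\psi_0,\psi_1)$ maximises $\int\psi_0\,\di\mu_0-\int\psi_1\,\di\mu_1$ over this set. By Kantorovich duality, every optimal coupling $\pi$ of $\mu_0$ and $\mu_1$ is concentrated on the set where $\psi_0(x)-\psi_1(y)=c(x,y)/\e$.

\textbf{Step 2: we have $\int_{B_i}\theta_i\,\di\mm\le C$.} The function $\log\theta_i$ is $C\e^{-2}$-Lipschitz. Hence
\begin{equation}\label{eq:pointwise}
\theta_i(x)\le C\e^{-2n-4}\mu_i(B_{\e^2}(x))\qquad\text{for all }x\in B_i.
\end{equation}
Since $c(x_0,x_1)=0$, we get $1/(P_0P_1)\le\theta_0(x_0)\theta_1(x_1)\le C\e^{-4n-8}$.

Let $D$ be the compact set of pairs with $|x-x_0|\ge\varrho/4$ or $|y-x_1|\ge\varrho/4$. As the maximum is strict, there is $\delta>0$ such that $k_0(x)-k_1(y)-c(x,y)/\e\le-3\delta$ on $D$ for all small $\e$. So $\theta_0(x)\theta_1(y)\le e^{-2\delta/\e}$ for $\pi$-almost every pair in $D$. One of the two factors is then at most $e^{-\delta/\e}$, which gives $\pi(D)\le Ce^{-\delta/\e}$. By \eqref{eq:pointwise}, $\theta_i\le1$ on $\{|x-x_i|\ge\varrho/2\}$ for small $\e$. On the rest of $B_i$ we have $\theta_i\le4\rho_i/\varrho^2$.

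\textbf{Step 3: convexity of the entropy.} Let $\phi_i:=b+\e\psi_i$. Then
\[
\phi_1(y)-\phi_0(x)\ge\tau+\frac\tau q\Big(\Big(\frac{\ell(x,y)}\tau\Big)^q-1\Big),
\]
with equality $\pi$-almost everywhere. Consider a pair of interior points at which equality holds and $\phi_0,\phi_1$ are differentiable. Let $\xi_0,\xi_1$ be the initial and final unit tangents of any maximiser between them. By Lemma \ref{lem:tame}(i) and its time reverse, $\di\phi_i=-(\ell/\tau)^{q-1}g(\xi_i,\cdot)$. Equivalently,
\[
\ell\,\xi_i=w_i:=\tau H(\di\phi_i),\qquad H(\omega):=-|\omega|_g^{q'-2}g^{-1}\omega.
\]
In particular, almost everywhere on $B_i$, $\di\phi_i$ lies in a compact set of timelike covectors that does not depend on $\e$. By Lemma \ref{lem:regularity}, the points of $\sZ_t(x,y)$ are $x+tw_0(x)+o(t)$, and those of $\sZ_{1-t}(x,y)$ are $y-tw_1(y)+o(t)$, uniformly. The functions $\sqrt{\rho_i}$, extended by zero, are Lipschitz. So \eqref{eq:convex} and Lemma \ref{lem:entropy}, used at both ends, give
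\begin{equation}\label{eq:twoends}
\int\di\rho_0(w_0)\,\di\mm\le\Ent(\mu_1)-\Ent(\mu_0)\le\int\di\rho_1(w_1)\,\di\mm.
\end{equation}

\textbf{Step 4: linearisation.} If $\xi$ is the unit vector in the direction of $H(\omega)$, then
\[
-DH(\omega)=|\omega|_g^{q'-2}\big(g^{-1}+(2-q')\,\xi\otimes\xi\big).
\]
This matrix is positive definite, and it equals $\sA$ at $\omega=\di b$. Let $\sA_i$ be its mean over the segment from $\di b+\e\,\di k_i$ to $\di\phi_i$. By Step 3, $\sA_i$ is bounded and uniformly positive definite. Since $\di k_i-\di\psi_i=(-1)^i\e\,\di\log\theta_i$, we have
\[
w_i/\tau=U-\e\,\sA\,\di k_i+(-1)^i\e^2\big(\sA_i\,\di\log\theta_i+O(1)\big).
\]
With $G_i:=\chi_i\,\di\log\theta_i$, uniform positivity gives
\[
\di\rho_i\big(\sA_i\,\di\log\theta_i+O(1)\big)=\theta_i\,(G_i+2\,\di\chi_i)\big(\sA_iG_i+O(1)\big)\ge-C\theta_i.
\]
We insert this into \eqref{eq:twoends} and use $\Div U=0$ and Step 2. The result is
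\[
\int Lk_0\,\di\mu_0\le\int Lk_1\,\di\mu_1+C\e.
\]
Letting $\e\to0$ gives $\min_{B_0}Lk_0\le\max_{B_1}Lk_1$. Letting $\varrho\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local} in case (b)]
Let $k$ be harmonic near a small closed ball $B$. For $\delta\ge0$, let $\zeta_\delta$ solve $L\zeta_\delta=\delta$ in $B$ with boundary values $\di k(U)$. On the compact set $\{(x,y)\in R_\tau:y\in B\}$, we have, uniformly as $\tau\to0$,
\[
k(x)-(k-\tau\zeta_\delta)(y)=\tau\big(\zeta_\delta-\di k(U)\big)(y)+o(\tau).
\]
If $\delta>0$, then by Lemma \ref{lem:twopoint} the left-hand side attains its maximum at a pair with $y\in\partial B$. So the maximum is $o(\tau)$. Every $y\in B$ occurs in such a pair of $R_\tau$ by Peano's theorem, hence $\zeta_\delta\le\di k(U)$ on $B$. Letting $\delta\to0$ and replacing $k$ by $-k$ shows that $\di k(U)=\zeta_0$ is harmonic. By \eqref{eq:principle}, $U$ has a $C^1$ local flow $F$, and $R_\tau$ is the graph of $F_\tau$.

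Now let $k$ be $C^1$ with $Lk$ continuous near $F_\tau(B)$. Let $\zeta_\delta$ solve $L\zeta_\delta=(Lk)\circ F_\tau+\delta$ in $B$ with boundary values $k\circ F_\tau$. For $\delta>0$, Lemma \ref{lem:twopoint} shows that $\zeta_\delta-k\circ F_\tau$ has no interior maximum. Arguing as before, we obtain
\[
L(k\circ F_\tau)=(Lk)\circ F_\tau.
\]
We apply this to harmonic coordinates $k^i$ and to their products. Since $L(k^ik^j)=2\sA(\di k^i,\di k^j)$, it follows that $F_\tau$ preserves $\sA$. It also preserves $U$, and hence $g$. Finally, $\Div U=0$ shows that it preserves $\mm$, and hence $V$.
\end{proof}

\section{The global splitting}\label{sec7}

By Proposition \ref{prop:local}, each point of $\Omega$ has a $C^1$ flow box. In it, $g=-\di t^2+h$, where $t=b$ and $h$ is the metric induced on a level set of $b$.

\begin{lemma}\label{lem:conservation}
If $\sigma$ is a $C^1$ maximiser in $\Omega$ with unit tangent, then $g(U,\dot\sigma)$ is constant.
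\end{lemma}
\begin{proof}
In a flow box, write a piece of $\sigma$ as $(t_s,x_s)$. Let $\Delta t$ be the increment of $t$, and let $l$ be the $h$-length of $x$. The reverse triangle inequality in the Minkowski plane gives
\[
\int\sqrt{\dot t^2-|\dot x|_h^2}\,\di s\le\sqrt{(\Delta t)^2-l^2},
\]
with equality only if the unit vector $(\dot t,|\dot x|_h)$ is constant. The right-hand side is attained by traversing the same spatial path at constant speed with respect to $t$. Since $\sigma$ is maximising, equality holds. So $\dot t=-g(U,\dot\sigma)$ is locally constant.
\end{proof}

\begin{proposition}\label{prop:everything}
We have $\Omega=M$.
\end{proposition}
\begin{proof}
Suppose not. As $\Omega$ is open and non-empty and $M$ is connected, there is an open coordinate ball $B\subset\Omega$ with a point $p\in\partial B\setminus\Omega$. The timelike vectors at $p$ are not contained in a hyperplane, so one of them points into $B$. After reversing time if necessary, it is a unit vector. We adapt the chart to it by an affine change of coordinates. Then $B$ is convex, and so it contains a cone
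\[
\mathcal C=\{0<x^0<r_0,\ |x'|<\kappa x^0\}
\]
for some $r_0,\kappa>0$.

Fix a small $r\in(0,r_0)$. Let $y=re_0$ and $x_j=r_je_0$, where $r_j\searrow0$, and let $\sigma^j$ be a maximiser from $x_j$ to $y$. By strong causality it lies in the ball $W$ of Lemma \ref{lem:regularity}. Its chord has slope zero. So it is $C^1$, and its tangents have slope at most $Cr^{\alpha/2}<\kappa$. Thus $\sigma^j$ stays in $\mathcal C\subset\Omega$, and its unit tangents lie in a fixed compact set.

By Lemma \ref{lem:conservation}, $g(U,\dot\sigma^j)$ has the same value at $x_j$ as at $y$, where it is bounded. Hence the vectors $U(x_j)$ are bounded. Lemma \ref{lem:closed} gives $p\in\Omega$, a contradiction.
\end{proof}

It remains to show that the flow is complete.

\begin{theorem}[Theorem \ref{mainthm}]
Under the hypotheses of Theorem \ref{mainthm}, let $S:=\{b=0\}$ and let $h$ be the metric induced on $S$. Then $(S,h)$ is complete, and $\Phi(t,x):=F_t(x)$ is a $C^1$-diffeomorphism from $\R\times S$ onto $M$. It satisfies $\Phi^*g=-\di t^2+h$, $V\circ\Phi(t,x)=V(x)$ and $\Phi(t,\gamma_0)=\gamma_t$.
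\end{theorem}
\begin{proof}
By Proposition \ref{prop:everything}, $b$ and $U$ are defined on all of $M$. Along a maximiser from $\gamma_s$ to $\gamma_t$, the function $b$ grows like proper time. So this maximiser is an integral curve of $U$, and $\gamma_t=F_t(\gamma_0)$ for all $t\in\R$.

Let $x\in M$, and let $c\colon[0,1]\to M$ be a $C^1$-path from $\gamma_0$ to $x$. Let $\Lambda>0$ bound its speed with respect to $\hat g=g+2\,\di b\otimes\di b$. Let $T^*$ be the supremum of all $T$ for which $F_t(c_s)$ is defined whenever $s\in[0,1]$ and $0\le t\le T-2\Lambda s$. For such $(t,s)$, consider the curve
\[
s'\mapsto F_{t+2\Lambda(s-s')}(c_{s'}),
\]
with $s'$ decreasing from $s$ to $0$. It is causal, because the flow preserves $\hat g$ and $U$. Hence $F_t(c_s)\le\gamma_{t+2\Lambda s}\le\gamma_T$.

If $T^*$ were finite, all these points and the path $c$ would lie in the compact set
\[
c([0,1])\cup\big(J^+(c([0,1]))\cap J^-(\gamma_{T^*})\big).
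\]
On a compact set the flow is defined for a uniform time, so $T^*$ could be increased. Thus $T^*=\infty$, and $F_t(x)$ is defined for all $t\ge0$. Negative times are symmetric.

Since $b\circ F_t=b+t$, the map $\Phi$ is a bijection. By Proposition \ref{prop:local}, it is a $C^1$-diffeomorphism with the stated properties. In particular, $S$ is connected. The $h$-ball of radius $R$ around $\gamma_0$ is contained in $S\cap J^+(\gamma_{-R})\cap J^-(\gamma_R)$, which is compact. Hence $(S,h)$ is complete.
\end{proof}

\begin{remark}\label{rem:continuous}
Continuity of $g$ is not enough for the conclusion of Theorem \ref{mainthm}. The following is a Lorentzian version of the spiral of Calabi and Hartman \cite{CH}. Let $J$ generate the boosts in the $(x^0,x^1)$-plane. Let $\phi$ be smooth on $(0,\infty)$, equal to $\log\log(1/r)$ near $0$ and to $0$ for $r\ge1$, with $\sup|r\phi'(r)|$ small. Put $\Psi(x):=e^{\phi(|x|)J}x$ and $\Psi(0):=0$. Away from the origin,
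\[
D\Psi=e^{\phi J}\Big(\mathrm{Id}+|x|\,\phi'(|x|)\,\frac{Jx\otimes x}{|x|^2}\Big).
\]
So $\Psi$ is a proper local diffeomorphism of $\R^n\setminus\{0\}$ which is the identity outside a ball. Hence it is a homeomorphism of $\R^n$. The metric $g:=\Psi^*\eta$ extends continuously by $g(0)=\eta$, and it is uniformly close to $\eta$.

A causal curve meets the origin at most once, so $\Psi$ identifies $(\R^n,\ell,\vol_g)$ with Minkowski space. In particular, $g$ is globally hyperbolic, and both (a) and (b) hold. The line $t\mapsto\Psi^{-1}(te_0)$ has the Busemann function $b=x^0\circ\Psi$. Since $b(re_0)=r\cosh\phi(r)$, this function is not Lipschitz at the origin. Hence there is no $C^1$ splitting along this line.
\end{remark}

\phantomsection
\end{document}
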